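\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\exl}{\operatorname{ex}^{\mathrm{lin}}}
\newcommand{\spl}{\operatorname{spex}^{\mathrm{lin}}}
\newcommand{\Nm}{\operatorname{Nm}}

\title{The K\H{o}v\'ari--S\'os--Tur\'an exponent for linear\\ hypergraphs of every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $r\ge3$, $s\ge2$ and $t>(s-1)!$ we construct linear $r$-uniform hypergraphs with $n$ vertices and $n^{2-1/s-o(1)}$ edges that contain no Berge triangle and no Berge-$K_{s,t}$. The exponent is best possible, and the condition on $t$ does not involve $r$. In particular, $r$-uniform hypergraphs of girth five can have $n^{3/2-o(1)}$ edges for every $r$. This bound was asserted without proof in 2015. Haymaker, Tait and Timmons found an obstacle to the intended proof, and for $r\ge7$ they obtained the exponent $10/7$. We also determine the exact order of magnitude when $r\le 2^{s-1}+1$ or $t>(r-2)(s-1)!$, and the asymptotics for $K_{3,3}$ when $r\le5$.
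\end{abstract}

\section{Introduction}

An $r$-uniform hypergraph, or \emph{$r$-graph}, is \emph{linear} if any two edges share at most one vertex. Its \emph{shadow} is the graph formed by the pairs that lie in an edge. A \emph{Berge-$F$} is a copy of the graph $F$ in the shadow, together with distinct hyperedges containing its edges. We write $\B F$ for the family of these configurations. One of them is the \emph{expansion} $F^+$, in which every edge of $F$ receives $r-2$ vertices of its own. A hypergraph has \emph{girth at least five} if it is linear and has no Berge-$C_3$ and no Berge-$C_4$.

Let $\exl_r(n,\mathcal F)$ and $\spl_r(n,\mathcal F)$ be the largest number of edges and the largest adjacency spectral radius of an $\mathcal F$-free linear $r$-graph on $n$ vertices. Throughout, $r,s,t$ are fixed, and implied constants may depend on all fixed parameters.

For $t\ge s\ge2$, Gao and Chang \cite{GC} and Fang, Gao, Chang and Hou \cite{FGCH} proved the K\H{o}v\'ari--S\'os--Tur\'an type bounds
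\begin{equation}\label{eq:upper}
\exl_r(n,K_{s,t}^+)=O(n^{2-1/s}),\qquad \spl_r(n,K_{s,t}^+)=O(n^{1-1/s}).
\end{equation}
For $r\ge 3$ and $t\ge s\ge3$, Fang and Gao \cite{FG} answered a question of She, Fan and Kang \cite{SFK} by proving
\begin{equation}\label{eq:FG}
\spl_r(n,K_{s,t}^+)\le\Big(\frac{(t-s+1)^{1/s}}{r-1}+o(1)\Big)n^{1-1/s}.
\end{equation}
Edges and spectral radius are related by the inequality $\rho(H)\ge r\,e(H)/n$ of \cite{CD}.

For graphs, the exponent $2-1/s$ is attained whenever $t>(s-1)!$, by the projective norm graphs of Alon, R\'onyai and Szab\'o \cite{ARS}. The basic question about \eqref{eq:upper} is whether the exponent is still attained when $K_{s,t}$ is fixed and $r$ is arbitrary.

\subsection*{Previous lower bounds}

The best results we know of are the following.
\begin{itemize}
\item \emph{Girth five.} Lazebnik and Verstra\"ete \cite{LV} showed that for $r=3$ the maximum is $(\frac16+o(1))n^{3/2}$. Timmons and Verstra\"ete \cite{TV} asserted that a method of Ruzsa \cite{Ru} gives $n^{3/2-o(1)}$ for every $r$, and several later papers used this claim. Haymaker, Tait and Timmons \cite{HTT} list these papers and explain an obstacle that had been overlooked. They proved $n^{3/2-o(1)}$ for $r\le6$ and $\Omega(n^{10/7})$ for all $r$.
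\item \emph{$K_{2,t}$.} Timmons \cite{Ti} constructed linear $r$-graphs with $\Omega(n^{3/2})$ edges and no Berge-$C_3$ or Berge-$K_{2,t}$, for $t\ge2r-3$. He describes the case of fixed $t$ and large $r$ as much more difficult.
\item \emph{$K_{s,t}$.} Extending a lower bound from \cite{GC}, Fang and Gao \cite{FG} proved $\exl_r(n,\B K_{s,t})=\Omega(n^{2-1/s})$ for $t>(s-1)!$ and $r\le(s+6)/4$. For arbitrary $r$, random deletion gives the exponent $2-\frac{s+t-2}{st-1}$. For $K_{3,3}$ this is $3/2$, while \eqref{eq:upper} gives $5/3$.
\end{itemize}
Each of these results that attains the exponent $2-1/s$ requires $r$ to be bounded in terms of $s$ and $t$.

\subsection*{New results}

Our main theorem removes the restriction on $r$.

\begin{theorem}\label{thm:main}
Let $r\ge3$, $s\ge2$ and $t>(s-1)!$. There is $C=C(r,s)$ such that, for all large $n$, some linear $r$-graph $H$ on $n$ vertices has at least
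\[
n^{2-1/s}\,e^{-C\sqrt{\log n}}
\]
edges, and every triangle and every copy of $K_{s,t}$ in its shadow lies inside a single edge of $H$. In particular, $H$ has no Berge-$C_3$ and no Berge-$K_{s,t}$.
\end{theorem}

The last assertion follows from linearity, since a pair inside an edge lies in no other edge. Combining the theorem with \eqref{eq:upper} and $\rho(H)\ge r\,e(H)/n$ gives the following.

\begin{corollary}\label{cor:main}
Let $r\ge3$.
\begin{enumerate}
\item[(a)] If $s\ge2$ and $t>(s-1)!$, then $\exl_r(n,K_{s,t}^+)=n^{2-1/s-o(1)}$ and $\spl_r(n,K_{s,t}^+)=n^{1-1/s-o(1)}$. The same holds for $\B K_{s,t}$ and for $\B K_{s,t}\cup\B C_3$.
\item[(b)] The maximum number of edges in an $n$-vertex $r$-graph of girth at least five is $n^{3/2-o(1)}$.
\end{enumerate}
\end{corollary}

For large $n$, the maximum in (b) equals the Brown--Erd\H{o}s--S\'os number $f_r(n,4r-4,4)$; see \cite{CFSZ}. So the exponent of that number is also determined for every $r$.

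In two ranges we remove the subpolynomial loss.

\begin{theorem}\label{thm:theta}
Let $r\ge3$ and $s\ge2$, and suppose that
\[
\text{(a)}\ \ t>(r-2)(s-1)!,\qquad\text{or}\qquad
\text{(b)}\ \ t>(s-1)!\ \text{ and }\ r\le2^{s-1}+1.
\]
Then there are linear $r$-graphs on $n$ vertices with $\Omega(n^{2-1/s})$ edges and $K_{s,t}$-free shadow. Hence $\exl_r(n,\B K_{s,t})$ and $\exl_r(n,K_{s,t}^+)$ are $\Theta(n^{2-1/s})$.
\end{theorem}

Part (b) replaces the linear range $r\le(s+6)/4$ of \cite{FG} by an exponential one. For $s=2$, part (a) replaces $t\ge2r-3$ by $t\ge r-1$. It also shows that the maximum number of copies of $K_r$ in a $K_{2,t}$-free graph is $\Theta(n^{3/2})$ for all $t\ge r-1$. The upper bound here holds because each edge lies in $O(1)$ cliques. For $t\le r-2$ the maximum is zero, since $K_r\supseteq K_{2,t}$.

Next, the constant in \eqref{eq:FG} is sharp for $K_{3,3}$ in small uniformities.

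\begin{theorem}\label{thm:K33}
For $r\in\{3,4,5\}$,
\[
\exl_r(n,K_{3,3}^+)=\frac{1+o(1)}{r(r-1)}\,n^{5/3},\qquad
\spl_r(n,K_{3,3}^+)=\frac{1+o(1)}{r-1}\,n^{2/3}.
\]
The same holds for $\B K_{3,3}$.
\end{theorem}

In Section~\ref{sec:sidon} we also show that the tool of Section~\ref{sec:behrend} gives $k$-fold Sidon sets of size $N^{1/2-o(1)}$ for every $k$.

We do not decide whether the loss in Theorem~\ref{thm:main} can always be removed. In particular, we do not obtain $\Omega(n^{3/2})$ edges at girth five for $r\ge4$. Nor do we reach the range $t\ge 9^{s+o(s)}$ that Bukh \cite{Bu} obtained for graphs.

\subsection*{The method}

Our hypergraph is $r$-partite. As in the construction of Ruzsa and Szemer\'edi \cite{RS}, its edges have the form $\{v+a_1w,\dots,v+a_rw\}$. A copy of $K_{s,t}$ in the shadow either has one side inside a single part, or contains a $4$-cycle through four different parts. We exclude the two cases by different arguments.

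For the first case, we write the projective norm graph as $\Nm(\det(x,y))=1$. Since
\[
\det(v+a_iw,\,v+a_jw)=(a_j-a_i)\det(v,w),
\]
one equation in $(v,w)$ controls all $\binom r2$ pairs of an edge. After rescaling, the graph between one part and the union of \emph{all} the other parts lies in a single norm graph. This is why $t$ need not grow with $r$.

In the second case, the directions $w$ satisfy a linear equation whose coefficients are the differences of the $a_i$ around the cycle. Behrend's construction \cite{Be} handles this equation if the $a_i$ increase along the cycle. Integers cannot increase along every cycle. We therefore take the $a_i$ to be algebraic integers whose real conjugates realise all $r!$ orders.

\section{Behrend's construction with conjugates}\label{sec:behrend}

Fix a finite set $\Lambda$ of primes. Put $R=\Z[\sqrt\ell:\ell\in\Lambda]\subset\mathbb R$ and $D=2^{|\Lambda|}$. The square roots of the $D$ products of subsets of $\Lambda$ form a $\Z$-basis of $R$, so $R\cong\Z[X_\ell:\ell\in\Lambda]/(X_\ell^2-\ell:\ell\in\Lambda)$. Each of the $D$ choices of signs $\sqrt\ell\mapsto\pm\sqrt\ell$ defines an automorphism $\tau$ of $R$. Let $\|x\|$ be the largest absolute value of a coordinate of $x$ in this basis. Fix $C_0$ such that $|\tau(x)|\le C_0\|x\|$ for all $x$ and $\tau$.

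Call a prime $p$ \emph{admissible} if $p\equiv-1\pmod{8\prod_{\ell\in\Lambda}\ell}$. By the prime number theorem for progressions, $[x/2,x]$ contains an admissible prime for all large $x$. By quadratic reciprocity and its supplements, every $\ell\in\Lambda$ is a square modulo an admissible $p$, while $-1$ is not. So we can fix a ring homomorphism $\phi:R\to\F_p$. It satisfies
\begin{equation}\label{eq:kernel}
x\ne0,\ \ \phi(x)=0\quad\Longrightarrow\quad \|x\|\ge P:=p^{1/D}/C_0 .
\end{equation}
Indeed, $\prod_\tau\tau(x)$ is a nonzero integer in the kernel of $\phi$, so $p\le(C_0\|x\|)^D$.

An equation
\begin{equation}\label{eq:convex}
\sum_{i=1}^k c_i(X_i-X_0)=0\qquad(c_1,\dots,c_k\in R)
\end{equation}
is \emph{convex} if some automorphism $\tau$ makes all the $\tau(c_i)$ positive. The automorphism may depend on the equation. We read \eqref{eq:convex} over $\F_p$ by applying $\phi$ to its coefficients.

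\begin{lemma}\label{lem:behrend}
Fix a finite family of convex equations. For every large admissible $p$ there is $B\subseteq\F_p$ with $|B|\ge p\,e^{-O(\sqrt{\log p})}$ in which each equation of the family has only constant solutions.
\end{lemma}

\begin{proof}
Choose an integer $L\ge2$ such that $\|\sum_ic_iy_i\|\le L\max_i\|y_i\|$ for every equation of the family and all $y_i\in R$. Put
\[
h=\lceil\sqrt{\log p}\,\rceil,\qquad M=\big\lfloor (P/L)^{1/h}/L\big\rfloor,\qquad b=LM .
\]
Then $Lb^h\le P$. For large $p$ we also have $M\ge(P/L)^{1/h}/(2L)$ and $\log M=O(\sqrt{\log p})$.

Let $\mathcal D$ be the set of the $M^D$ elements of $R$ with all coordinates in $\{0,\dots,M-1\}$. For $\mathbf x=(x_0,\dots,x_{h-1})\in\mathcal D^h$ define two elements of $R$:
\[
f(\mathbf x)=\sum_j x_jb^j,\qquad Q(\mathbf x)=\sum_jx_j^2 .
\]
The map $f$ is injective, and the coordinates of $f(\mathbf x)$ lie in $[0,b^h)$. By \eqref{eq:kernel}, $\phi\circ f$ is injective too.

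Since $\|Q(\mathbf x)\|=O(hM^2)$, the map $Q$ takes $O((hM^2)^D)=e^{O(\sqrt{\log p})}$ values. Also
\[
|\mathcal D^h|=M^{Dh}\ge(P/L)^D(2L)^{-Dh}=p\,e^{-O(\sqrt{\log p})}.
\]
Let $Y$ be a largest fibre of $Q$. Then $B=\phi(f(Y))$ has the required size.

Suppose that $\mathbf x^{(0)},\dots,\mathbf x^{(k)}\in Y$ give a solution of \eqref{eq:convex} in $\F_p$. Put $\delta_j=\sum_ic_i(x^{(i)}_j-x^{(0)}_j)$. The element
\[
\delta=\sum_j\delta_jb^j=\sum_ic_i\big(f(\mathbf x^{(i)})-f(\mathbf x^{(0)})\big)
\]
satisfies $\phi(\delta)=0$ and $\|\delta\|<Lb^h\le P$, so $\delta=0$. The first nonzero $\delta_j$, if there were one, would therefore lie in $bR$. But $\|\delta_j\|<LM=b$, so all $\delta_j$ vanish. Using $(x-y)^2=x^2-y^2-2y(x-y)$, we get
\[
\sum_ic_i\sum_j\big(x_j^{(i)}-x_j^{(0)}\big)^2
=\sum_ic_i\big(Q(\mathbf x^{(i)})-Q(\mathbf x^{(0)})\big)-2\sum_jx_j^{(0)}\delta_j=0 .
\]
This is an identity in $R$. Apply an automorphism $\tau$ with all $\tau(c_i)>0$. The left side becomes a positive combination of squares of real numbers. Hence $\tau(x_j^{(i)}-x_j^{(0)})=0$ for all $i,j$, and all the $\mathbf x^{(i)}$ are equal.
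\end{proof}

\begin{lemma}\label{lem:orders}
If $|\Lambda|=\binom r2$, there are $\alpha_1,\dots,\alpha_r\in R$ such that, for every ordering $i_1,\dots,i_r$ of $[r]$, some automorphism $\tau$ satisfies $\tau(\alpha_{i_1})<\dots<\tau(\alpha_{i_r})$.
\end{lemma}

\begin{proof}
Write $\Lambda=\{\ell_{ij}:i<j\}$, and put $K=\max\sqrt{\ell_{ij}}$ and $T=rK$. For $i<j$ choose an integer multiple $b_{ij}$ of $\sqrt{\ell_{ij}}$ in $[T,T+K]$, and put $b_{ji}=-b_{ij}$. Let $\alpha_i=\sum_{j\ne i}b_{ij}$.

Given an ordering, choose the signs defining $\tau$ so that $\tau(b_{ij})>0$ exactly when $j$ precedes $i$. Then the sum for $\tau(\alpha_{i_k})$ has $k-1$ positive and $r-k$ negative terms. Therefore
\[
|\tau(\alpha_{i_k})-(2k-r-1)T|\le(r-1)K<T,
\]
and $\tau(\alpha_{i_k})$ increases with $k$.
\end{proof}

\begin{proposition}\label{prop:rainbow}
Let $r\ge3$ and $|\Lambda|=\binom r2$. For every large admissible $p$ there are distinct $a_1,\dots,a_r\in\F_p$ and a set $B\subseteq\F_p$ of size at least $p\,e^{-O(\sqrt{\log p})}$ with the following property. If $k\ge 3$, the indices $i_1,\dots,i_k\in[r]$ are distinct, $i_{k+1}=i_1$, and $w_1,\dots,w_k\in B$ satisfy
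\begin{equation}\label{eq:cycle}
\sum_{l=1}^k(a_{i_{l+1}}-a_{i_l})\,w_l=0,
\end{equation}
then $w_1=\dots=w_k$.
\end{proposition}

\begin{proof}
Put $a_i=\phi(\alpha_i)$, with $\alpha_i$ from Lemma~\ref{lem:orders}. These are distinct for large $p$, by \eqref{eq:kernel}. Equation \eqref{eq:cycle} is the image under $\phi$ of
\[
\sum_{l=1}^{k-1}(\alpha_{i_{l+1}}-\alpha_{i_l})(w_l-w_k)=0 .
\]
This equation is convex by Lemma~\ref{lem:orders}. There are finitely many such equations, so Lemma~\ref{lem:behrend} applies.
\end{proof}

The equations \eqref{eq:cycle} also arise in the theory of hash families \cite{SG}. Wei, Zhang and Ge \cite{WZG} proved a version of Proposition~\ref{prop:rainbow} by a different method; see also \cite{WG}. Their $a_i$ are integers growing with $p$, and their loss is $e^{O((\log p)^\gamma)}$ for some $\gamma<1$. That version could be used below, at the cost of this error term.

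\section{A norm hypergraph}

Let $s\ge2$ and $m=s-1$. For a prime power $q$, let $E=\F_{q^m}$, and let $\Nm:E\to\F_q$ be the norm, $\Nm(x)=x^{1+q+\dots+q^{m-1}}$. Exactly $(q^m-1)/(q-1)$ elements have norm $1$, and $\Nm(\lambda)=\lambda^m$ for $\lambda\in\F_q$. For $u,v\in E^2$, write $[u,v]$ for their determinant.

We use the following theorem of Koll\'ar, R\'onyai and Szab\'o \cite{KRS}. \emph{Let $\gamma_{kl}$ and $\beta_k$ $(k,l\in[m])$ be elements of a field, with $\gamma_{kl}\ne\gamma_{k'l}$ whenever $k\ne k'$. Then the system $\prod_{l=1}^m(x_l-\gamma_{kl})=\beta_k$ $(k\in[m])$ has at most $m!$ solutions.}

Taking $x_l=x^{q^{l-1}}$ shows that, for distinct $\gamma_1,\dots,\gamma_m\in E$, a system $\Nm(x-\gamma_k)=\beta_k$ $(k\in[m])$ has at most $m!$ solutions $x\in E$. The next lemma is the argument of \cite{ARS} in homogeneous coordinates.

\begin{lemma}\label{lem:norm}
Let $u_1,\dots,u_s\in E^2$ be pairwise linearly independent over $E$, and let $\beta_1,\dots,\beta_s\in\F_q^*$. The vectors $v\in E^2$ with $\Nm([u_k,v])=\beta_k$ for all $k\in[s]$ lie in at most $(s-1)!$ one-dimensional $E$-subspaces.
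\end{lemma}

\begin{proof}
The vectors $u_1,u_s$ form a basis. For $k\le s-1$ we can write $u_k=\lambda_k(u_1-\gamma_ku_s)$ with $\lambda_k\ne0$, and the $\gamma_k$ are distinct. A solution $v$ has $[u_s,v]\ne0$, and the ratio $x=[u_1,v]/[u_s,v]$ determines the subspace $Ev$. This ratio satisfies
\[
\Nm(x-\gamma_k)=\frac{\beta_k}{\beta_s\Nm(\lambda_k)}\qquad(1\le k\le s-1),
\]
so it takes at most $(s-1)!$ values.
\end{proof}

\begin{proposition}\label{prop:base}
Let $r\ge3$ and $s\ge2$, let $p\ge2r$ be prime, and let $a_1,\dots,a_r\in\F_p$ be distinct. There are an $s$-dimensional $\F_p$-space $W$, disjoint sets $V_1,\dots,V_r\subseteq W$, and a linear $r$-graph $H_0$ on $\bigcup_iV_i$ such that:
\begin{enumerate}
\item[(i)] every edge has the form $\{v+a_1w,\dots,v+a_rw\}$, with $v,w\in W$ and $v+a_iw\in V_i$;
\item[(ii)] $H_0$ has at least $\frac14(rs)^{-r}p^{2s-1}$ edges;
\item[(iii)] in the shadow, any $s$ vertices have at most $(s-1)!$ common neighbours in each part $V_j$;
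\item[(iv)] in the shadow, any $s$ vertices of one part have at most $(s-1)!$ common neighbours in total.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $q=p$ and $W=E\times\F_p\subseteq E^2$. The \emph{slope} of $(y,z)\in W$ with $z\ne0$ is $y/z\in E$. Two such vectors are proportional over $E$ exactly when their slopes agree.

\emph{Vertices.} Let $\mu=\{\zeta\in\F_p^*:\zeta^m=1\}$, so $|\mu|\le m$. For each $\xi\in E$, choose a colour $c(\xi)\in[r]$ and a set $T_\xi$ of representatives for the cosets of $\mu$ in $\F_p^*$. Make all these choices uniformly and independently. Put
\[
V_i=\{(z\xi,z):\ c(\xi)=i,\ z\in T_\xi\}.
\]
A given vector of $W$ with nonzero last coordinate lies in $V_i$ with probability $1/(r|\mu|)\ge1/(rs)$. For vectors with distinct slopes, these events are independent.

\emph{Edges.} Call $(v,w)\in W^2$ a \emph{candidate} if $\Nm([v,w])=1$ and the vectors $w,\ v+a_1w,\dots,v+a_rw$ all have nonzero last coordinate. Write $v=(y,z)$ and $w=(y',z')$, so that $[v,w]=yz'-y'z$. Choosing $z',z,y',y$ in this order shows that the number of candidates is
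\[
(p-1)(p-r)\,p^m\,\frac{p^m-1}{p-1}\ \ge\ \tfrac14p^{2s-1}.
\]
The edges of $H_0$ are the sets $\{v+a_1w,\dots,v+a_rw\}$, where $(v,w)$ is a candidate with $v+a_iw\in V_i$ for all $i$. Any two vertices of an edge determine $(v,w)$. So $H_0$ is linear, and different pairs give different edges. We have
\begin{equation}\label{eq:det}
[v+a_iw,\,v+a_jw]=(a_j-a_i)[v,w].
\end{equation}
Hence the $r$ vectors $v+a_iw$ of a candidate have distinct slopes, and the candidate gives an edge with probability at least $(rs)^{-r}$. Fix a choice for which (ii) holds.

\emph{Common neighbours.} By \eqref{eq:det}, if $x\in V_i$ and $y\in V_j$ are adjacent in the shadow, then
\begin{equation}\label{eq:adj}
\Nm([x,y])=(a_j-a_i)^m\ne0 .
\end{equation}

We claim that distinct vertices with a common neighbour have distinct slopes. Suppose that $x$ and $x'$ have the same slope $\xi$ and a common neighbour $y$. Then $x$ and $x'$ lie in the same part, and $x'=\lambda x$ with $\lambda\in\F_p^*$. By \eqref{eq:adj}, $\Nm([x',y])=\Nm([x,y])\ne0$, so $\lambda^m=1$. Since $T_\xi$ meets each coset of $\mu$ once, $x=x'$. This proves the claim.

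Let $u_1,\dots,u_s$ be distinct vertices with a common neighbour, where $u_k\in V_{i_k}$. By the claim, they are pairwise linearly independent over $E$, and their common neighbours have distinct slopes.

Every common neighbour $y\in V_j$ satisfies $\Nm([u_k,y])=(a_j-a_{i_k})^m\ne0$ for all $k$. So Lemma~\ref{lem:norm} gives (iii).

Now suppose that all $i_k$ equal $i$. For a common neighbour $y\in V_j$, put $\tilde y=y/(a_j-a_i)$. Then $\Nm([u_k,\tilde y])=1$ for all $k$, and this system does not depend on $j$. Since $\tilde y$ has the same slope as $y$, Lemma~\ref{lem:norm} gives (iv).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix $\Lambda$ with $|\Lambda|=\binom r2$, and choose an admissible prime $p\in[\frac12n^{1/s},n^{1/s}]$. Take $a_1,\dots,a_r$ and $B$ from Proposition~\ref{prop:rainbow}, and then $H_0$ from Proposition~\ref{prop:base}. Call $w$ the \emph{direction} of the edge $\{v+a_iw:i\in[r]\}$. An edge is determined by its direction and any one of its vertices.

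Identify $W$ with $\F_p^s$ by choosing a basis. For $w_0\in W$, let $H$ consist of the edges of $H_0$ whose direction lies in $w_0+B^s$. If $w_0$ is uniformly random, each edge is kept with probability $(|B|/p)^s$. So for some $w_0$,
\[
e(H)\ge(|B|/p)^s\,e(H_0)\ge n^{2-1/s}e^{-C\sqrt{\log n}},
\]
where $C$ depends only on $r$ and $s$. The hypergraph $H$ is linear and has at most $p^s\le n$ vertices. Add isolated vertices to make the number exactly $n$.

Call a cycle in the shadow of $H$ \emph{rainbow} if its vertices lie in distinct parts.

\medskip\noindent\textbf{Claim.} \emph{Every rainbow cycle lies inside a single edge of $H$.}
\smallskip

Let $x_1\dots x_k$ be a rainbow cycle with $x_l\in V_{i_l}$, where indices are read cyclically. Let $e_l$ be the edge containing $x_l$ and $x_{l+1}$, and let $w_l$ be its direction. Then $x_{l+1}-x_l=(a_{i_{l+1}}-a_{i_l})w_l$. Sum over $l$. Since the coefficients add up to zero, we obtain
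\[
\sum_{l=1}^k(a_{i_{l+1}}-a_{i_l})(w_l-w_0)=0 .
\]
Each $w_l-w_0$ lies in $B^s$. Proposition~\ref{prop:rainbow}, applied in each coordinate, gives $w_1=\dots=w_k$. Thus $e_l$ and $e_{l+1}$ have the same direction and a common vertex, so they are equal. This proves the claim.

\medskip
Every triangle of the shadow is rainbow, so it lies inside an edge.

Consider a copy of $K_{s,t}$ in the shadow, with sides $S$ and $T$ of sizes $s$ and $t>(s-1)!$. By Proposition~\ref{prop:base}(iv), $S$ meets at least two parts. By Proposition~\ref{prop:base}(iii), so does $T$. No part meets both $S$ and $T$, because the parts are independent sets.

Fix $y,y'\in T$ in different parts. For any $x\in S$ there is $x'\in S$ in a different part, and then $xyx'y'$ is a rainbow cycle. By the claim, $x$ lies in an edge containing $y$ and $y'$. By linearity there is only one such edge $e$, so $S\subseteq e$. In the same way $T$ lies in a single edge. That edge contains $y$ and $y'$, so it is $e$. \qed

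\section{Proof of Theorem~\ref{thm:theta}}

The upper bounds follow from \eqref{eq:upper}, so we only need the constructions.

\smallskip
(a) Take $H_0$ from Proposition~\ref{prop:base}, with a prime $p\in[\frac12n^{1/s},n^{1/s}]$. A set of $s$ vertices inside one part has at most $(s-1)!$ common neighbours. Any other set of $s$ vertices meets at least two parts, so its common neighbours lie in at most $r-2$ parts. It therefore has at most $(r-2)(s-1)!$ common neighbours, and the shadow is $K_{s,t}$-free.

\smallskip
(b) Let $m=s-1$, and let $q=2^j$ be as large as possible subject to $j\equiv1\pmod m$ and $q^s\le n$. Then $q=\Theta(n^{1/s})$. Let $E=\F_{q^m}$ and $U=\{x\in E:\Nm(x)=1\}$.

Define a graph $G$ whose vertices are the orbits $Uv$ with $v\in E^2\setminus\{0\}$. Join $Uv$ and $Uw$ if $[v,w]\in U$. This relation is symmetric in characteristic two. The graph has $(q^m+1)(q-1)\le n$ vertices and is $q^m$-regular, so $e(G)=\Theta(n^{2-1/s})$.

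If $Uv$ and $U\lambda v$ have a common neighbour, then $\lambda\in U$. So distinct vertices with a common neighbour span distinct $E$-subspaces. By Lemma~\ref{lem:norm}, $G$ is $K_{s,t}$-free.

The field $E$ contains $\F_{2^m}$. Since $q\equiv2\pmod{2^m-1}$, the number $1+q+\dots+q^{m-1}$ is divisible by $2^m-1$. Hence $\F_{2^m}^*\subseteq U$. It follows that the vectors $(1,0)$ and $(x,1)$, for $x\in\F_{2^m}$, give a clique of size $2^m+1\ge r$.

Every edge of $G$ has representatives with $[v,w]=1$, so $\mathrm{SL}_2(E)$ acts transitively on the edges. Thus every edge lies in the same number $d\ge1$ of copies of $K_r$. There are $d\,e(G)/\binom r2$ copies in all. Each shares an edge with at most $d\binom r2$ copies, counting itself. A greedy choice therefore gives at least $e(G)/\binom r2^2$ edge-disjoint copies. Their vertex sets form a linear $r$-graph whose shadow is contained in $G$. \qed

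\section{Proof of Theorem~\ref{thm:K33}}

By \eqref{eq:FG} and $\rho(H)\ge r\,e(H)/n$, it suffices to construct a linear $r$-graph on at most $n$ vertices with $K_{3,3}$-free shadow and $(1-o(1))n^{5/3}/(r(r-1))$ edges. We use a variant of Brown's graph \cite{Br} that contains $K_5$, and then pack cliques as in \cite{FG}.

We need two standard facts.
\begin{itemize}
\item For odd $p$, a nondegenerate quadratic form in $d\ge2$ variables over $\F_p$ takes each nonzero value $p^{d-1}+O(p^{d-2})$ times.
\item A $\Delta$-regular hypergraph of fixed uniformity, with $\Delta\to\infty$ and all codegrees $o(\Delta)$, has a matching covering all but an $o(1)$ fraction of its vertices \cite{PS}.
\end{itemize}

Let $p>5$ be a prime with $p\equiv2\pmod3$, so that $-3$ is not a square. Let $X=\{x\in\F_p^5:\sum_ix_i=0\}$, with the usual dot product. This is a nondegenerate $4$-dimensional space of discriminant $5$. Let $G$ have vertex set $\{x\in X:x\cdot x=20\}$, and join $x$ and $y$ if $x\cdot y=-5$. The five permutations of $(4,-1,-1,-1,-1)$ form a $K_5$.

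\emph{$G$ is $K_{3,3}$-free.} Adjacent vertices $x,y$ have Gram determinant $375$. So the plane $\{x,y\}^\perp\subseteq X$ has discriminant $5/375$, which is $3$ up to a square. As $-3$ is not a square, this plane contains no nonzero vector $u$ with $u\cdot u=0$.

Suppose that three distinct collinear points $y$, $y+\lambda u$, $y+\lambda' u$ are neighbours of $x$. Then $x\cdot u=y\cdot u=u\cdot u=0$, which we have just excluded. Thus any three neighbours of a vertex are affinely independent. They lie in a hyperplane that misses the origin, so they are linearly independent. In a $K_{3,3}$, one side would therefore impose three independent linear equations on the other. The other side would then be collinear, a contradiction.

\emph{Counting.} The graph has $(1+o(1))p^3$ vertices. The neighbours of $x$ are the vectors $-x/4+u$ with $u\perp x$ and $u\cdot u=75/4$. Hence $e(G)=(\frac12+o(1))p^5$. The common neighbours of adjacent vertices $x,y$ are the vectors $-(x+y)/3+u$ with $u\perp x,y$ and $u\cdot u=50/3$. So each edge lies in $p+O(1)$ triangles.

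\emph{Packing.} The Gram matrices of an edge and of a triangle are nonsingular, with determinants $375$ and $6250$. By Witt's extension theorem, the orthogonal group of $X$ is transitive on edges and on triangles. So every triangle lies in a $K_5$, and every edge lies in the same number $\Delta=\Omega(p)$ of copies of $K_r$.

Two distinct edges span at least three vertices, and three vertices have at most two common neighbours. So two distinct edges lie together in $O(1)$ copies of $K_r$. Apply the matching theorem to the hypergraph on $E(G)$ whose edges are the edge sets of the copies of $K_r$. It gives $(1-o(1))p^5/(r(r-1))$ edge-disjoint copies, and their vertex sets form the required $r$-graph. By the prime number theorem for progressions, we can take $p=(1-o(1))n^{1/3}$ with $|V(G)|\le n$. \qed

\section{An application to $k$-fold Sidon sets}\label{sec:sidon}

A solution of $\sum_{i=1}^4c_ix_i=0$ is \emph{trivial} if $\sum_{i:x_i=u}c_i=0$ for every value $u$. A set is \emph{$k$-fold Sidon} if it has only trivial solutions to all such equations with integers $|c_i|\le k$ and $\sum_ic_i=0$. Lazebnik and Verstra\"ete \cite{LV} introduced these sets to construct hypergraphs of girth five, and conjectured that their size can be of order $\sqrt N$.

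Ruzsa \cite{Ru} treated single equations by combining a parabola with Behrend's construction. His method is adapted to families of equations in \cite{HTT} and in \cite[Appendix~A]{FMS}. The argument of \cite{HTT} needs certain positive discriminants to be non-residues simultaneously. With Lemma~\ref{lem:behrend} we can instead make them all residues. The following statement may overlap with the results of \cite{FMS}, and nothing above depends on it.

\begin{proposition}
For fixed $k$ and all large $N$, there is a $k$-fold Sidon set in $\Z/N\Z$ of size at least $N^{1/2}e^{-O(\sqrt{\log N})}$.
\end{proposition}

\begin{proof}
We may assume $k\ge2$. Let $\Lambda$ be the set of primes up to $k$, and let $p$ be admissible with $\sqrt N/(8k)\le p\le\sqrt N/(4k)$. Consider a nontrivial solution in $\F_p$ of
\begin{equation}\label{eq:parabola}
\sum_ic_ix_i=\sum_ic_ix_i^2=0,
\end{equation}
where $|c_i|\le k$ and $\sum_ic_i=0$. Any three distinct vectors $(1,x,x^2)$ are linearly independent, and $p$ is large. So all four $c_i$ are nonzero and all four $x_i$ are distinct.

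Relabel so that $c_1$ and $c_3$ have the same sign. Put $\alpha=c_1(c_1+c_3)$, which is nonzero modulo $p$. Put $\Delta=c_1c_2c_3c_4$ and $y_i=x_i-x_4$. The $y_i$ also satisfy \eqref{eq:parabola}, and eliminating $y_3$ gives
\[
(\alpha y_1+c_1c_2y_2)^2=\Delta\,y_2^2 .
\]
So $\Delta$ is a square modulo $p$. Since $|\Delta|$ is a nonzero square modulo $p$ and $-1$ is not a square, we have $\Delta>0$, and so $\sqrt\Delta\in R$. For one of the two numbers $\beta=c_1c_2\pm\sqrt\Delta$, and $\gamma=-\alpha-\beta$, we obtain
\[
\alpha x_1+\phi(\beta)x_2+\phi(\gamma)x_4=0 .
\]
Neither $\beta$ nor $\gamma$ is zero, since $x_1,x_2,x_4$ are distinct. Two of the real numbers $\alpha,\beta,\gamma$ have the same sign, so up to sign this is a convex equation. It belongs to a finite list depending only on $k$. Let $B\subseteq\F_p$ be given by Lemma~\ref{lem:behrend} for this list. Then \eqref{eq:parabola} has only trivial solutions in $B$.

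Write $\overline x\in\{0,\dots,p-1\}$ for the representative of $x\in\F_p$, and let
\[
A=\{\overline x+4kp\,\overline{x^2}:x\in B\}\subseteq[0,4kp^2).
\]
Since $16k^2p^2\le N$, a solution in $A$ modulo $N$ is a solution in $\Z$. Reducing it modulo $4kp$ gives $\sum_ic_i\overline{x_i}=0$, because this sum has absolute value less than $4kp$. Then $\sum_ic_i\overline{x_i^2}=0$ as well. So \eqref{eq:parabola} holds, and the solution is trivial. Finally, $|A|=|B|$.
\end{proof}

\end{document}
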